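# Convergence of finite volume–finite element schemes for compressible MHD to weak solutions for γ > 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and She proved that two implicit upwind schemes for isentropic compressible MHD converge weakly to dissipative solutions, whose momentum equation contains defect measures. Convergence of schemes to genuine weak solutions was known for $\gamma>3$. We prove that both schemes converge to renormalized weak solutions without defects, for $\gamma>1$ in two dimensions and $\gamma>4/3$ in three, in an explicit range of the artificial diffusion parameter. This includes $\gamma=5/3$ and $\gamma=7/5$. Density, momentum and magnetic field converge strongly. We add no artificial pressure and assume no bounds on the numerical solution.

## 1. Introduction

In $Q=(0,T)\times\Omega$, in dimension $d=2,3$, consider
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
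&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\mu\Delta u+\nu\nabla\operatorname{div}u+\operatorname{curl}B\times B,\\
&\partial_tB=\operatorname{curl}(u\times B)-\alpha\operatorname{curl}\operatorname{curl}B,\qquad \operatorname{div}B=0 .
\end{aligned}\tag{1.1}
$$
Here $p(\rho)=a\rho^\gamma$, $a,\mu,\alpha>0$ and $\nu\ge0$. Put $H=p/(\gamma-1)$, and write $b^\sharp(y)=b(y)-yb'(y)$ for a function $b$.

We abbreviate $L^s(0,T;L^r(\Omega))$ to $L^sL^r$. The subscript "loc" means on $(0,T)\times\Omega'$ for every $\Omega'\Subset\Omega$. Primes on exponents denote conjugates.

### Previous results

Karper [3] proved convergence of a scheme for the time-dependent compressible Navier–Stokes equations to weak solutions for $\gamma>3$. The same restriction appears in [4, 5] and in the MHD result of Ding and Mao [6].

For smaller $\gamma$, the known limits are dissipative or measure-valued solutions, which are identified only when a classical solution exists. See [7, 8] for Navier–Stokes, and Li and She [1, Theorem 2.5], [2] for MHD. Feireisl, Lukáčová-Medviďová, She and Yuan [9] obtain weak solutions of the Navier–Stokes–Fourier system from a finite volume scheme, assuming uniformly bounded numerical solutions. Perrin and Saleh [10] reach $\gamma>3/2$ for the stationary Navier–Stokes equations.

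At the continuous level, Hu and Wang [11] constructed weak solutions of three-dimensional MHD for $\gamma>3/2$. For Navier–Stokes, recent preprints reach $\gamma>4/3$ on the torus (Hong, Peng and Zhu [12]) and $\gamma>9/8$ on $\mathbb R^3$ (Liu and Zhang [13]). These constructions take several successive limits and use an artificial pressure.

### The schemes

Let $Q_h$ be the piecewise constants, and let $\hat v\in Q_h$ denote the cell average of $v$. The time step satisfies $ch\le\Delta t\le Ch$ and $T/\Delta t\in\mathbb N$. Discrete functions are constant on each interval $(t^{k-1},t^k]$. Set $g^\triangleleft(t)=g(t-\Delta t)$, $\delta_tg=g-g^\triangleleft$ and $D_t=\delta_t/\Delta t$.

* **Scheme I.** $\Omega$ is a bounded connected Lipschitz polytope, with $u=0$ and $B\times n=0$ on $\partial\Omega$. The meshes are simplicial, shape regular and quasi-uniform. $V_h$ is the Crouzeix–Raviart space with zero means on boundary faces. The vector $u_\sigma$ is the mean of $u_h$ on the face $\sigma$. The operators $\nabla_h,\operatorname{div}_h$ act cellwise.
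* **Scheme II.** $\Omega=\mathbb T^d$ is divided into cubes of side $h$, and $V_h=Q_h^d$. The vector $u_\sigma$ is the average of the two adjacent values. The operator $\nabla_h$ uses forward differences and $\operatorname{div}_h$ uses central differences.

In both cases $\mathcal N_h\subset H_0(\operatorname{curl})$ is the lowest order Nédélec space. On the torus all boundary conditions are void.

For $\sigma=K|K'$ put $u_{\sigma,K}=u_\sigma\cdot n_{\sigma,K}$. With $y^-=\max(-y,0)$, the diffusive upwind flux is
$$
F_{\sigma,K}(g)=g_Ku_{\sigma,K}+(u_{\sigma,K}^-+h^\varepsilon)(g_K-g_{K'}),\qquad 
\mathcal D(g)_K=\frac1{|K|}\sum_{\sigma\subset\partial K}|\sigma|F_{\sigma,K}(g),
$$
with $F_{\sigma,K}=0$ on $\partial\Omega$. Put $m_h=\rho_h\hat u_h$ and $f_h=\operatorname{curl}B_h\times B_h^\triangleleft$. The schemes determine $(\rho_h,u_h,B_h)\in Q_h\times V_h\times\mathcal N_h$ by
$$
\begin{aligned}
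&D_t\rho_h+\mathcal D(\rho_h)=0,\\
&\int (D_tm_h+\mathcal D(m_h)-f_h)\cdot v+\mu\nabla_hu_h:\nabla_hv+(\nu\operatorname{div}_hu_h-p(\rho_h))\operatorname{div}_hv=0,\\
&\int D_tB_h\cdot \psi+(\alpha\operatorname{curl}B_h-u_h\times B_h^\triangleleft)\cdot\operatorname{curl}\psi=0
\end{aligned}\tag{1.2}
$$
for all $v\in V_h$ and $\psi\in\mathcal N_h$. These are the schemes of [1]. In Scheme II we take the sign of the Lorentz force and the coefficient $\nu$ from (1.1). Discrete solutions exist, conserve mass and keep the density positive [1, Lemma 4.1 and §4.3].

The data satisfy $0\le\rho_0\in L^\gamma$, $\int\rho_0>0$, $\sqrt{\rho_0}u_0\in L^2$, $B_0\in L^2$ and $\operatorname{div}B_0=0$. We assume
$$
0<\rho_h^0\to\rho_0\ \text{in }L^\gamma,\qquad \sqrt{\rho_h^0}\,\hat u_h^0\to\sqrt{\rho_0}\,u_0\ \text{in }L^2,\qquad B_h^0\to B_0\ \text{in }L^2 .
$$
Such approximations always exist, because the initial velocity enters only through $\hat u_h^0\in Q_h^d$.

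### The result

A *weak solution* is a triple with
$$
0\le\rho\in L^\infty L^\gamma,\quad \sqrt\rho\,u,\ B\in L^\infty L^2,\quad u\in L^2H_0^1,\quad B\in L^2H_0(\operatorname{curl})
$$
that has the following three properties.

1. It solves (1.1), with the initial data, in the sense of distributions on $[0,T)\times\Omega$.
2. For $b\in C^1([0,\infty))$ with compactly supported derivative and $\theta\in C_c^1([0,T)\times\overline\Omega)$,
$$
\iint b(\rho)(\partial_t\theta+u\cdot\nabla\theta)+b^\sharp(\rho)\,\theta\operatorname{div}u+\int b(\rho_0)\theta(0)=0. \tag{1.3}
$$
3. With $E=\int\frac12\rho|u|^2+H(\rho)+\frac12|B|^2$, for a.e. $\tau$,
$$
E(\tau)+\int_0^\tau\!\!\int\mu|\nabla u|^2+\nu|\operatorname{div}u|^2+\alpha|\operatorname{curl}B|^2\le E(0).
$$

In particular, the defect measures $\mu_c,\mu_B$ of [1] are absent.

**Theorem 1.** *Let $0<\varepsilon<1$. Assume either that $d=2$ and $\gamma>1$, or that $d=3$, $\gamma>4/3$ and*
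$$
(10\gamma-9)(2\gamma-2-\varepsilon)>6\gamma(3-2\gamma)(1+\varepsilon). \tag{1.4}
$$
*Then every sequence of solutions of Scheme I or II with $h\to0$ has a subsequence such that*
$$
\rho_h\to\rho\ \text{in }L^1(Q)\cap L^\gamma_{\rm loc},\qquad \sqrt{\rho_h}\,\hat u_h\to\sqrt\rho\,u\ \text{in }L^2_{\rm loc},
$$
$$
m_h\to\rho u\ \text{in }L^1(Q),\qquad B_h\to B\ \text{in }L^2(Q),\qquad (u_h,\nabla_hu_h)\rightharpoonup(u,\nabla u)\ \text{in }L^2(Q),
$$
*and $(\rho,u,B)$ is a weak solution.*

Condition (1.4) is automatic for $\gamma\ge3/2$. It holds for $\gamma=7/5$ if $\varepsilon\le1/3$, and for every $\gamma>4/3$ if $\varepsilon\le2/63$. We make no claim for the remaining parameters allowed in [1], in particular for $\varepsilon\ge1$, or for $d=3$ and $\gamma\le4/3$.

To my knowledge the theorem is new even for $B\equiv0$. It also yields weak solutions of three-dimensional MHD for $4/3<\gamma\le3/2$, below the range of [11].

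**Method.** Numerical diffusion puts a source, bounded only in $L^1$, into the renormalized continuity equation. The Lions–Feireisl argument [14, 15] would pair this source with the unbounded potential $\Delta^{-1}\operatorname{div}(\rho u)$. In Section 2 we truncate that potential instead. Truncation at a high level gives equi-integrability of the pressure. Truncation of its oscillation at a low level gives the effective viscous flux identity. The second device is borrowed from Boccardo and Murat [16]; compare [17].

For $d=3$ and $\gamma\le3/2$ we also need more integrability of the momentum. Section 4 obtains it from the optimal transport test field of [12], which we localize and show to be stable under the numerical errors.

## 2. A compactness theorem

This section does not depend on the scheme. Here $\Omega$ is a bounded Lipschitz domain or the torus.

Let $\mathcal B$ consist of the concave $b\in C^1([0,\infty))$ with $0\le b(y)\le C_b\log(2+y)$. Such functions are nondecreasing and satisfy $0\le b^\sharp\le b$. Fix a smooth concave $T_1$ with $T_1(y)=y$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. Put $T_k(y)=kT_1(y/k)$.

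**Theorem 2.** *Let $\gamma>1$, $q>1$, $2<s<\infty$ and $\frac{2d}{d+2}<r<2$. Let each $\rho_n\ge0$ and $m_n$ be Lipschitz from $[0,T]$ to $L^\infty(\Omega)$, with no uniformity in $n$. Assume:*

**(H1)** *$\rho_n$ is bounded in $L^\infty L^\gamma$ and $\rho_n(0)\to\rho_0$ in $L^1$. The sequence $m_n$ is bounded in $L^\infty L^1\cap L^sL^r_{\rm loc}$. Also $u_n\rightharpoonup u$ in $L^2H^1$, with $u\in L^2H^1_0$.*

**(H2)** *On each $(0,T)\times\Omega'$, for large $n$,*
$$
\partial_tm_n+\operatorname{div}(m_n\otimes u_n)+\nabla p(\rho_n)=\mu\Delta u_n+\nu\nabla\operatorname{div}u_n+f_n+\operatorname{div}\Sigma_n,
$$
*where $f_n$ is bounded in $L^2L^1$ and $\Sigma_n\to0$ in $L^q$.*

**(H3)** *For each $b\in\mathcal B$ and $\Omega'$, uniformly in $0\le\theta\in L^sW_0^{1,r}(\Omega')$,*
$$
\Lambda_n^b(\theta):=\iint\theta\,\partial_tb(\rho_n)-b(\rho_n)u_n\cdot\nabla\theta-b^\sharp(\rho_n)\,\theta\operatorname{div}u_n\ \ge\ -o(1)\|\theta\|_{L^sW^{1,r}} .
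$$

**(H4)** *There are $\delta_k\to0$ such that $\limsup_n\Lambda_n^{T_k}(\theta)\le\delta_k\|\theta\|_\infty$ for all $0\le\theta\in C_c^\infty([0,T)\times\Omega)$.*

*Then a subsequence of $\rho_n$ converges in $L^1(Q)\cap L^\gamma_{\rm loc}$, and the limit satisfies (1.3).*

We use an elementary pairing lemma several times.

**Lemma 3.** *Let $O\subset\Omega$ be open and $1<\ell,s_0<\infty$. Let $g_n$ be bounded in $L^{s_0}L^{\ell'}(O)$, with $\int g_n\psi\to0$ in $L^{s_0}(0,T)$ for all $\psi\in C_c^\infty(O)$. Let $N_n(t)\in a_n(t)\mathcal K$, where $\mathcal K\subset L^\ell(O)$ is compact and $a_n\ge0$ is bounded in $L^{s_0'}(0,T)$. Then $\iint\zeta g_nN_n\to0$ for every $\zeta\in C([0,T]\times\overline O)$.*

*Proof.* Cover the compact set $\bigcup_t\zeta(t)\mathcal K$ by finitely many $\delta$-balls centred at test functions $\psi_i$. Then $|\int\zeta g_nN_n|\le a_n(\delta\|g_n\|_{\ell'}+\sum_i|\int g_n\psi_i|)$. Integrate in time, let $n\to\infty$, and then let $\delta\to0$. ∎

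### Proof of Theorem 2

Write $p_n=p(\rho_n)$ and $\kappa=\mu+\nu$. Choose $r_1>r'$ such that $H^1$ embeds compactly in $L^{r_1}$. After decreasing $q>1$, we have $q\le6/5$, $\frac1q\ge\frac12+\frac1s$ and $\frac1q\ge\frac1r+\frac1{r_1}$.

**Step 1: the momentum potential.** Fix a ball $O\Subset\Omega$ and $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$. On the torus, take $O$ small and regard it as a subset of $\mathbb R^d$. Let $A_i=\partial_i\Delta^{-1}$ and $R_{ij}=\partial_iA_j$ on $\mathbb R^d$. Set
$$
\varphi_n=A\cdot(\chi m_n).
$$
This sequence is bounded in $L^sW^{1,r}(O)\cap L^\infty L^{6/5}(O)$. Multiply (H2) by $\chi$ and apply $A\,\cdot$ to obtain
$$
X_n:=(\partial_t+u_n\cdot\nabla)\varphi_n=-\chi(p_n-\kappa\operatorname{div}u_n)+N_n+e_n . \tag{2.1}
$$
Here $e_n=A\cdot(\chi\operatorname{div}\Sigma_n)\to0$ in $L^q$, and
$$
N_n=[u_{n,j},R_{ij}](\chi m_{n,i})+A\cdot k_n,
$$
$$
k_n=\chi f_n+m_n(u_n\cdot\nabla\chi)+(p_n-\nu\operatorname{div}u_n)\nabla\chi+\mu\big(\nabla(u_n\cdot\nabla\chi)-2(\nabla\chi\cdot\nabla)u_n-u_n\Delta\chi\big).
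$$

The sequence $k_n$ is bounded in $L^qL^1$, and $A:L^1(O)\to L^q(O)$ is compact.

The map $(v,g)\mapsto[v,R_{ij}]g$ is bounded from $L^{r_1}(O)\times L^r(O)$ to $L^q(O)$. For smooth $v$ it is compact in $g$, since its kernel is bounded by $C|x-y|^{1-d}$. By Rellich's theorem it therefore maps bounded subsets of $H^1\times L^r$ to precompact subsets of $L^q$. Hence
$$
N_n(t)\in a_n(t)\mathcal K,\qquad \mathcal K\subset L^q(O)\text{ compact},\qquad \|a_n\|_{L^q(0,T)}\le C. \tag{2.2}
$$
In particular, $Z_n=X_n+\chi p_n$ and $Y_n=\partial_t\varphi_n+\chi p_n$ are bounded in $L^q((0,T)\times O)$.

**Step 2: the pressure is locally equi-integrable.** Multiply the definition of $Y_n$ by $\mathbf 1_{\{\varphi_n>M\}}$ and integrate:
$$
\iint_{\{\varphi_n>M\}}\chi p_n\le\int_O(\varphi_n(0)-M)_++\iint_{\{\varphi_n>M\}}|Y_n|\le CM^{-c}
$$
for $M\ge1$ and some $c>0$.

Next use (H3) with $b(y)=\log(1+y)$ and $\theta=\chi(2M-\varphi_n)_+$. We have
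$$
(\partial_t+u_n\cdot\nabla)\theta=\chi\mathbf 1_{\{\varphi_n<2M\}}(\chi p_n-Z_n)+(2M-\varphi_n)_+\,u_n\cdot\nabla\chi .
$$
Integration by parts in time gives
$$
\begin{aligned}
\iint_{\{\varphi_n<2M\}}\chi^2b(\rho_n)p_n\le{}&\int b(\rho_n)\theta\,\Big|_{t=T}+o(1)\|\theta\|_{L^sW^{1,r}}\\
&+C\int_0^T\!\!\int_O b(\rho_n)\Big(|Z_n|+(|u_n|+|\nabla u_n|)(M+|\varphi_n|)\Big).
\end{aligned}
$$
The right side is at most $C(M)$. Indeed, $b(\rho_n)$ is bounded in $L^\infty L^\ell$ for every finite $\ell$, and $W^{1,r}\subset L^\ell$ for some $\ell>2$. Combining the two estimates,
$$
\iint_{\{\rho_n>k\}}\chi^2p_n\le CM^{-c}+\frac{C(M)}{\log(1+k)} .
$$
Let $k\to\infty$ and then $M\to\infty$. Since $O$ and $\chi$ are arbitrary, the claim follows.

**Step 3: the effective viscous flux.** Pass to a subsequence such that $m_n$ converges weakly in $L^sL^r_{\rm loc}$ and $(\rho_n,\operatorname{div}u_n)$ generates a Young measure. Bars denote averages with respect to this measure. For equi-integrable quantities these averages are the weak limits. Let $\rho$ be the weak limit of $\rho_n$.

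Fix a bounded $b\in\mathcal B$. For $0\le\psi\in C_c^\infty(\Omega)$ put $y_n(t)=\int b(\rho_n)\psi$. Taking $\theta=\mathbf 1_{\{y_n'<0\}}\psi$ in (H3) bounds the negative variation of the bounded sequence $y_n$. So $y_n$ is bounded in $BV(0,T)$, and Lemma 3 applies to $g_n=b(\rho_n)-\overline b$. It gives
$$
b(\rho_n)u_n\rightharpoonup\overline b\,u\ \text{in }L^2L^{r'},\qquad (b(\rho_n)-\overline b)N_n\to0\ \text{in distributions}. \tag{2.3}
$$

By Step 2, $\partial_t\varphi_n$ is equi-integrable. Hence $\varphi_n\to\varphi$ in $L^1$, where $\varphi\in W^{1,1}((0,T)\times O)\cap L^sW^{1,r}$.

Let $G_\delta(y)=\max(-\delta,\min(y,\delta))$ and $0\le\zeta\in C_c^\infty((0,T)\times O)$. Both functions
$$
\theta^\pm=\zeta\,\big(\delta\pm G_\delta(\varphi_n-\varphi)\big)
$$
are nonnegative and bounded in $L^sW^{1,r}$. Insert them in (H3) and integrate by parts in time. Every term in which $G_\delta$ is not differentiated is $O(\delta)$. Using both signs, we get
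$$
\limsup_n\Big|\iint_{\{|\varphi_n-\varphi|<\delta\}}\zeta\, b(\rho_n)(\partial_t+u_n\cdot\nabla)(\varphi_n-\varphi)\Big|\le C\delta .
$$
The integrand is equi-integrable, and the measure of $\{|\varphi_n-\varphi|\ge\delta\}$ tends to zero. We may therefore drop the restriction on the domain and then let $\delta\to0$. By (2.3),
$$
b(\rho_n)X_n\rightharpoonup\overline b\,(\partial_t+u\cdot\nabla)\varphi\quad\text{weakly in }L^1 .
$$
This also holds for $b\equiv1$, so $(b(\rho_n)-\overline b)X_n\rightharpoonup0$. Now (2.1) and (2.3) give
$$
\overline{p\,b}-\overline p\,\overline b=\kappa\big(\overline{b\operatorname{div}u}-\overline b\operatorname{div}u\big)\quad\text{a.e. in }Q. \tag{2.4}
$$

The remaining steps adapt the argument of [15]. We write it in terms of Young measures, as in [13], and keep track of the measure source.

**Step 4: size of the oscillations.** Put $D=\big(\overline{|\operatorname{div}u|^2}\big)^{1/2}\in L^2(Q)$. Let $\varsigma_k$ be the standard deviation of $T_k$ under the Young measure. We have
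$$
(p(y)-p(y'))(T_k(y)-T_k(y'))\ge a|T_k(y)-T_k(y')|^{\gamma+1}.
$$
Average in $y$ and $y'$, and use Jensen's inequality and (2.4):
$$
\tfrac a2\varsigma_k^{\gamma+1}\le\kappa\big(\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u\big)\le\kappa\varsigma_kD. \tag{2.5}
$$
Thus $\varsigma_k\le CD^{1/\gamma}$. By Fatou's lemma, the standard deviation of the density itself is at most $CD^{1/\gamma}$. Hence $|T_k(\rho)-\overline{T_k}|\le CD^{1/\gamma}$, and dominated convergence gives
$$
T_k(\rho)-\overline{T_k}\to0\quad\text{in }L^2(Q). \tag{2.6}
$$

Put $g_k=\overline{T_k^\sharp\operatorname{div}u}$. We have $0\le T_k^\sharp\le T_k\mathbf 1_{(k,\infty)}$, and the Young measure has finite second moments a.e. So $g_k\to0$ a.e. On $\{\overline{T_k}\le M\}$ we also have $|g_k|\le D(M+CD^{1/\gamma})$. Hence, for every $M$,
$$
g_k\mathbf 1_{\{\overline{T_k}\le M\}}\to0\quad\text{in }L^1(Q). \tag{2.7}
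$$

**Step 5: the limit is renormalized.** For bounded $b\in\mathcal B$ and $0\le\theta\in C_c^\infty([0,T)\times\Omega)$, (H3) and (2.3) give
$$
-\iint\Big(\overline b\,(\partial_t\theta+u\cdot\nabla\theta)+\overline{b^\sharp\operatorname{div}u}\;\theta\Big)-\int b(\rho_0)\theta(0)\ge0. \tag{2.8}
$$
Thus $\partial_t\overline{T_k}+\operatorname{div}(\overline{T_k}u)=g_k+\omega_k$ with datum $T_k(\rho_0)$. Here $\omega_k\ge0$ is a measure on $[0,T)\times\Omega$, of mass at most $\delta_k$ by (H4).

Now let $b$ be as in (1.3). Mollify the last equation in $x$. The commutator tends to zero in $L^1_{\rm loc}$ by the DiPerna–Lions lemma [18], since $\overline{T_k}\in L^\infty$ and $u\in L^2H^1$. For fixed $x$, the mollified function is $BV$ in time. In the one-dimensional chain rule, the mollified measure contributes at most $\|b'\|_\infty$ times itself. Removing the mollification, we get
$$
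\begin{aligned}
\Big|\iint b(\overline{T_k})(\partial_t\theta+u\cdot\nabla\theta)+\big(b^\sharp(\overline{T_k})\operatorname{div}u+b'(\overline{T_k})g_k\big)\theta&+\int b(T_k(\rho_0))\theta(0)\Big|\\
&\le\delta_k\|b'\|_\infty\|\theta\|_\infty .
\end{aligned}
$$
Since $\overline{T_k}\to\rho$ a.e., (2.7) yields (1.3) for $\theta$ compactly supported in space.

Both (1.3) and (2.8) extend to $\theta\in C_c^1([0,T)\times\overline\Omega)$. Indeed, standard boundary cutoffs $\chi_\delta$ satisfy $\iint|u||\nabla\chi_\delta|\to0$ by Hardy's inequality.

**Step 6: strong convergence.** Let $L_k(y)=y\int_y^\infty T_k(\tau)\tau^{-2}d\tau$, with $L_k(0)=0$. This function is continuous and is constant for $y\ge3k$. It satisfies $L_k^\sharp=T_k$ and $L_k''=-T_k'/y$.

Use $b=L_k(\cdot+\delta)$ in (1.3) and (2.8), with $\theta=T-t$, which is admissible by approximation. As $\delta\to0$, we have $b\to L_k$ and $b^\sharp\to T_k$ uniformly. Subtracting and using the first inequality of (2.5), we obtain
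$$
0\le\iint\big(L_k(\rho)-\overline{L_k}\big)\le\iint(T-t)\big(T_k(\rho)-\overline{T_k}\big)\operatorname{div}u .
$$
The right side tends to zero by (2.6). The nonnegative function $L_k(\rho)-\overline{L_k}$ is nondecreasing in $k$, because $L_{k+1}-L_k$ is concave. So it vanishes for every $k$.

As $L_k$ is strictly concave on $[0,k]$, the Young measure of $\rho_n$ is the Dirac mass at $\rho$. Thus $\rho_n\to\rho$ in measure. Step 2 and Vitali's theorem finish the proof. ∎

## 3. Discrete estimates

In Sections 3 and 4 we drop the index $h$ on the unknowns. A tilde denotes linear interpolation in time: $\tilde g=\lambda g+(1-\lambda)g^\triangleleft$, where $\lambda(t)$ runs from $0$ to $1$ on each step. Define
$$
(Jg)_K=\sum_{K'}|g_{K'}-g_K|,\qquad U_K=(J\hat u)_K+\max_{\sigma\subset\partial K}|u_\sigma-\hat u_K|,
$$
where $K'$ runs over the face neighbours of $K$.

We use inverse inequalities and the following standard estimates (see [8, 19]). They hold for $g\in Q_h$ and $\Phi\in H^1(\Omega)$, with $\ell\le6$ if $d=3$ and $\ell<\infty$ if $d=2$:
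$$
\Big\|g-\frac1{|\Omega|}\int g\Big\|_\ell\le Ch^{-1}\|Jg\|_2,\qquad \|u-\hat u\|_2+\|U\|_2\le Ch\|\nabla_hu\|_2, \tag{3.1}
$$
$$
\Big|\int u\otimes\nabla\Phi+\Phi\nabla_hu\Big|+\Big|\int u\cdot\nabla\Phi+\Phi\operatorname{div}_hu\Big|\le Ch\|\nabla_hu\|_2\|\nabla\Phi\|_2 . \tag{3.2}
$$

### Entropy production

For $b\in C^1([0,\infty))$ set
$$
\omega^b=\partial_tb(\tilde\rho)+\mathcal D(b(\rho))-b^\sharp(\rho)\operatorname{div}_hu .
$$
In both schemes,
$$
\mathcal D(g)_K=g_K(\operatorname{div}_hu)_K+\sum_{K'}c_{KK'}(g_K-g_{K'}),\qquad c_{KK'}=\frac{|\sigma|}{|K|}(u_{\sigma,K}^-+h^\varepsilon)\ge ch^{\varepsilon-1}.
$$
Subtract $b'(\rho_K)$ times the discrete continuity equation from $\omega^b$. This gives
$$
\omega^b_K=\big(b'(\tilde\rho_K)-b'(\rho_K)\big)D_t\rho_K+\sum_{K'}c_{KK'}\big[b(\rho_K)+b'(\rho_K)(\rho_{K'}-\rho_K)-b(\rho_{K'})\big]. \tag{3.3}
$$
So $\omega^b$ is linear in $b$, and it is nonnegative for concave $b$.

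### Energy

As in [1], test (1.2) with $-|\hat u|^2/2$, $u$ and $B$. The magnetic coupling terms cancel. Each interior face contributes the nonnegative term
$$
\tfrac12|\sigma|\big(\rho^{\rm up}|u_{\sigma,K}|+h^\varepsilon(\rho_K+\rho_{K'})\big)|\hat u_K-\hat u_{K'}|^2,
$$
where $\rho^{\rm up}$ is the upwind value. Also $\int\omega^{-H}=-\frac d{dt}\int H(\tilde\rho)-\int p(\rho)\operatorname{div}_hu$.

Let $E_h=\int\frac12\rho|\hat u|^2+H(\rho)+\frac12|B|^2$. At grid times $\tau$ we obtain
$$
E_h(\tau)+\int_0^\tau\!\!\int\Big(\mu|\nabla_hu|^2+\nu|\operatorname{div}_hu|^2+\alpha|\operatorname{curl}B|^2+\omega^{-H}+\frac{\rho^\triangleleft|\delta_t\hat u|^2+|\delta_tB|^2}{2\Delta t}\Big)\le E_h(0). \tag{3.4}
$$

The mass and the $L^\gamma$ bound imply $\int\sqrt\rho\ge c$. The mean of $\hat u$ is therefore bounded by $C(\|\sqrt\rho\,\hat u\|_2+\|\nabla_hu\|_2)$. Hence $u,\hat u,U$ are bounded in $L^2L^\ell$, with $\ell$ as in (3.1). Moreover, $f$ is bounded in $L^2L^1$.

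By homogeneity, $H(y)-H(x)-H'(x)(y-x)\ge c(y^{\gamma/2}-x^{\gamma/2})^2$. Integrating (3.3) with $b=-H$ over each time step gives
$$
\|\delta_t\rho^{\gamma/2}\|_{L^2(Q)}^2\le Ch,\qquad \|J\rho^{\gamma/2}\|_{L^2(Q)}^2\le Ch^{1-\varepsilon}. \tag{3.5}
$$
The function $T_k+Ck^{1-\gamma}H$ is convex for a fixed large $C$. Hence
$$
0\le\omega^{T_k}\le Ck^{1-\gamma}\omega^{-H},\qquad \|\omega^{T_k}\|_{L^1(Q)}\le Ck^{1-\gamma}. \tag{3.6}
$$

### Consistency

Let $j(g)$ be the lowest order Raviart–Thomas field with normal components $F_{\sigma,K}(g)$. The local Raviart–Thomas space contains the constants. Comparing $F_{\sigma,K}(g)$ with $g_K\hat u_K\cdot n_{\sigma,K}$ therefore gives
$$
\operatorname{div}j(g)=\mathcal D(g),\qquad |j(g)-g\hat u|+h|\mathcal D(g)|\le CW(g), \tag{3.7}
$$
where
$$
W(g)=(1+|\hat u|+U)Jg+U|g| .
$$

Let $\Pi$ be the Crouzeix–Raviart interpolant in Scheme I and the cell average in Scheme II. For Lipschitz $\psi$ with compact support in $\Omega$,
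$$
\int\mu\nabla_hu:\nabla_h\Pi\psi+(\nu\operatorname{div}_hu-p(\rho))\operatorname{div}_h\Pi\psi=\int(\mathbb S_h-\mathbb P_h):\nabla\psi .
$$
In Scheme I this holds with $\mathbb S_h=\mu\nabla_hu+\nu(\operatorname{div}_hu)\mathbb I$ and $\mathbb P_h=p(\rho)\mathbb I$, because $\nabla_h\Pi\psi=\widehat{\nabla\psi}$.

In Scheme II, each term of each entry of these matrices is replaced by an average of its translates by vectors of length at most $h$. This is because difference quotients commute with $\Pi$ and are averages of derivatives.

Take $v=\Pi\psi$ in (1.2). Use (3.7), $\Delta t\ge ch$ and $\|\Pi\psi-\psi\|_{L^1(K)}\le Ch\|\nabla\psi\|_{L^1(K)}$. We obtain
$$
\Big|\int D_tm\cdot\psi-(m\otimes\hat u+\mathbb P_h-\mathbb S_h):\nabla\psi-f\cdot\Pi\psi\Big|\le C\int\big(W(m)+|\delta_tm|\big)|\nabla\psi| . \tag{3.8}
$$

## 4. Integrability of the momentum

**Proposition 4.** *Under the assumptions of Theorem 1, $m$ and $m^\triangleleft$ are bounded in $L^sL^r_{\rm loc}$ for some $s>2$ and $r\in(\frac{2d}{d+2},2)$.*

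If $\gamma>d/2$, this follows from (3.4) with $r=2\gamma/(\gamma+1)$. For the rest of this section let $d=3$ and $4/3<\gamma\le3/2$.

### A monotone field

The field below is a whole-space version of the one in [12], which builds on Serre [20] and Gozlan and Juillet [21]. We prove the properties we need. Fix a probability space, and let $\mathcal H$ be the Hilbert space of square integrable random vectors in $\mathbb R^3$.

**Lemma 5.** *Let $M\ge1$. To each $X\in\mathcal H$ one can assign a gradient field $G_X$ on $\mathbb R^3$ with $|G_X|\le1$ and $0\le\nabla G_X\le M\mathbb I$, such that:*

*(a) if the law of $X$ dominates $g\,dx$, with $g\ge0$, then $\operatorname{div}G_X\ge\min(M,g^{1/3})$ a.e.;*

*(b) the vectors $\xi=G_X(X)$ and $\xi'=G_{X'}(X')$ satisfy $\|\xi-\xi'\|^2\le M\langle\xi-\xi',X-X'\rangle$.*

*Proof.* Let $O_1$ be the centred ball of volume one. Let $\Phi(Y)$ be the maximum of $\int y\cdot z\,d\pi$ over all couplings $\pi$ of the law of $Y$ with Lebesgue measure on $O_1$. By the gluing lemma, $\Phi$ is convex and Lipschitz on $\mathcal H$.

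Let $Y$ be the minimizer of $\Phi(Y)+\frac M2\|X-Y\|^2$. Then $\xi=M(X-Y)\in\partial\Phi(Y)$. Monotonicity gives $\langle\xi-\xi',Y-Y'\rangle\ge0$, which is the inequality in (b).

By Kantorovich duality [22], there is a convex $1$-Lipschitz function $\phi$ such that
$$
\Phi(Y')\le\mathbb E\phi(Y')+\int_{O_1}\phi^*\qquad\text{for all }Y'\in\mathcal H,
$$
with equality for $Y'=Y$. Hence $Y$ also minimizes $\mathbb E[\phi(Y)+\frac M2|X-Y|^2]$. So $Y=\operatorname{prox}(X)$, where $\operatorname{prox}=(\mathrm{id}+M^{-1}\partial\phi)^{-1}$.

Put $G=G_X=M(\mathrm{id}-\operatorname{prox})$. This is the gradient of the Moreau envelope of $\phi$, so it has the stated bounds. Also $\xi=G(X)$.

For (a), enlarge the probability space so that it carries a vector $Z$, uniform on $O_1$ and optimally coupled to $Y$. Then $Z\in\partial\phi(Y)$ almost surely.

Suppose that $G$ is differentiable at $x$ and $\operatorname{div}G(x)<M$. Then $\nabla\operatorname{prox}(x)$ is invertible. The fibre of $\operatorname{prox}$ through $x$ is the convex set $y+M^{-1}\partial\phi(y)$, where $y=\operatorname{prox}(x)$. This fibre must therefore be $\{x\}$, so $\partial\phi(y)=\{G(x)\}$.

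If $E$ is a compact set of such points, then $X\in E$ implies $Z\in G(E)$ almost surely. By the area formula,
$$
\int_Eg\le|G(E)|\le\int_E\det\nabla G\le\int_E(\operatorname{div}G)^3 .
$$
This proves (a). ∎

### Proof of Proposition 4

**Step 1: the numerical errors.** Put $\beta=1-\frac{2+\varepsilon}{2\gamma}$. By (1.4), $0<\beta<1/3$. Set $z=\sqrt\rho\,\hat u$ and
$$
\Theta=(1+|\hat u|+U)\big(J\sqrt\rho+|\delta_t\sqrt\rho|\big)+\sqrt\rho\,U+\sqrt{\rho^\triangleleft}\,|\delta_t\hat u| .
$$
Use $|\sqrt x-\sqrt y|^\gamma\le|x^{\gamma/2}-y^{\gamma/2}|$, (3.5), and the inverse inequality from $L^{2\gamma}$ to $L^3$. They give
$$
\|J\sqrt\rho\|_{L^2L^3}+\|\delta_t\sqrt\rho\|_{L^2L^3}\le Ch^{1-\frac3{2\gamma}}h^{\frac{1-\varepsilon}{2\gamma}}=Ch^\beta .
$$
By (3.1) and (3.5), $\|\rho^{\gamma/2}\|_{L^2L^6}^2\le Ch^{-1-\varepsilon}$. An inverse inequality and interpolation with $L^\infty L^2$ give, respectively,
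$$
\|\sqrt\rho\|_{L^2L^\infty}\le Ch^{\beta-1},\qquad \iint\rho^{5\gamma/3}\le Ch^{-1-\varepsilon}. \tag{4.1}
$$
Together with (3.1) and (3.4), these bounds yield
$$
\|\Theta\|_{L^1L^2}\le Ch^\beta. \tag{4.2}
$$

We have $|\delta_tz|\le\Theta$, and $|z_K-z_{K'}|\le\Theta_K+\Theta_{K'}$ for neighbouring cells. Writing $m=\sqrt\rho\,z$ gives
$$
W(m)\le C\big((\sqrt\rho+|z|+\Theta)Jz+\Theta|z|\big).
$$
With $\rho^*=\rho+J\rho+\rho^\triangleleft$, we also have
$$
W(\rho)+|\delta_tm|\le C\sqrt{\rho^*}\,\Theta. \tag{4.3}
$$
Since $z$ and $Jz$ are bounded in $L^\infty L^2$, it follows that at each time
$$
\|W(m)\|_1+\|\delta_tm\|_1+\|\delta_t(z\otimes z)\|_1\le C\|\Theta\|_2. \tag{4.4}
$$

**Step 2: a regular flow.** Let $\eta(x)=c_hh^{-3}(e^{-|x|/h}-h^3)_+$, normalized to have integral one. It is supported in $|x|\le3h|\log h|$. For $|y|\le Ch$ and small $h$, it satisfies $\eta(y)\ge ch^{-3}$ and $\eta(x+y)\le C(\eta(x)+1)$. Extending functions by zero outside $\Omega$, we deduce
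$$
\eta*\rho\ge c\rho,\qquad \eta*\mathbb P_h\ge c\,p(\rho)\mathbb I,\qquad \eta*J\rho\le C(1+\eta*\rho). \tag{4.5}
$$

Work on a fixed large ball containing $\overline\Omega$ in Scheme I, and on the torus in Scheme II. Define
$$
\varrho=1+\eta*\tilde\rho,\qquad v=\frac{\eta*j(\rho)}\varrho,\qquad w=\frac{\eta*\tilde m}\varrho .
$$
Then $\partial_t\varrho+\operatorname{div}(\varrho v)=0$ exactly. The mass $\mathfrak m=\int\varrho$ is bounded above and below. Let $X_t$ be the flow of $v$, started from a random point with density $\varrho(0)/\mathfrak m$. Since $v$ is Lipschitz in $x$, the point $X_t$ has density $\varrho(t)/\mathfrak m$.

The Cauchy–Schwarz inequality gives
$$
\varrho\,w\otimes w\le\eta*\widetilde{z\otimes z}\quad\text{as matrices},\qquad \int\varrho|w|^2\le C. \tag{4.6}
$$
Put $e(t)=(\int\varrho|v-w|^2)^{1/2}$. By (3.7) and (4.3), $\varrho^2|v-w|^2\le C(\eta*\rho^*)(\eta*\Theta^2)$. By (4.5), $\lambda(1-\lambda)\,\eta*\rho^*\le C\varrho$. Hence
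$$
e\le C(\lambda(1-\lambda))^{-1/2}\|\Theta\|_2 .
$$
The weight is integrable in $\lambda$, and $\Theta$ is constant in time on each step. So
$$
\int_0^Te\,dt\le Ch^\beta. \tag{4.7}
$$

**Step 3: the test field.** Fix a small ball $O$ whose double $2O$ satisfies $2O\Subset\Omega$. Fix $\Gamma\in C_c^\infty(2O;\mathbb R^3)$ with $\Gamma(x)=x$ on $O$. Let $G_t$ be the field of Lemma 5 for the random vector $\Gamma(X_t)$. Set
$$
\xi(t)=G_t(\Gamma(X_t)),\qquad V=(\nabla\Gamma)^T\,G_t\circ\Gamma .
$$
The field $V$ is a gradient supported in $2O$, with
$$
|V|\le C,\qquad -C\mathbb I\le\nabla V\le CM\mathbb I .
$$
Thus $|\nabla V+C\mathbb I|^2\le CM\operatorname{tr}(\nabla V+C\mathbb I)$. Integrating over $2O$ gives $\|\nabla V\|_2\le C\sqrt M$. On $O$ we have $V=G_t$, so Lemma 5(a) and (4.5) give
$$
\nabla V\ge0,\qquad\operatorname{div}V\ge c\lambda^{1/3}\min(M,\rho^{1/3})\quad\text{a.e. on }O. \tag{4.8}
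$$

Put $a_v=(\nabla\Gamma\,v)(t,X_t)=\frac d{dt}\Gamma(X_t)$ and $a_w=(\nabla\Gamma\,w)(t,X_t)$. By Lemma 5(b), $\xi$ is Lipschitz in $\mathcal H$ and $\|\dot\xi\|^2\le M\langle\dot\xi,a_v\rangle$ for a.e. $t$. Equivalently, $\|\dot\xi-\frac M2a_v\|\le\frac M2\|a_v\|$. Therefore
$$
\langle a_w,\dot\xi\rangle\ge\tfrac M2\big(\langle a_w,a_v\rangle-\|a_w\|\|a_v\|\big)\ge-M\|a_w\|\|a_w-a_v\|\ge-CMe .
$$

The function $I(t)=\mathfrak m\langle a_w,\xi\rangle=\int\varrho w\cdot V$ is Lipschitz, and $|I|\le C$. Differentiate it, using
$$
\varrho(\partial_t+v\cdot\nabla)w=\eta*D_tm+\operatorname{div}(\varrho w\otimes v).
$$
The term containing $\nabla^2\Gamma$ is bounded by $C\int\varrho|w||v|\le C(1+e)$. Replacing $w\otimes v$ by $w\otimes w$ costs at most $CMe$. Thus
$$
I'\ge\int D_tm\cdot(\eta*V)-\int\varrho\,w\otimes w:\nabla V-C-CMe .
$$

Apply (3.8) with $\psi=\eta*V$, and bound the errors by (4.4):
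$$
I'\ge\int\big(\eta*\widetilde{z\otimes z}-\varrho\,w\otimes w+\eta*\mathbb P_h\big):\nabla V-C\big(1+\|f\|_1+\sqrt M\|\nabla_hu\|_2\big)-CM(e+\|\Theta\|_2).
$$
The matrix in parentheses is bounded in $L^1$. By (4.5) and (4.6) it is at least $c\,p(\rho)\mathbb I$. Use (4.8) on $O$ and $\nabla V\ge-C\mathbb I$ elsewhere. Then integrate in time, using (4.2) and (4.7):
$$
\int_0^T\!\!\int_O\rho^\gamma\min(M,\rho^{1/3})\le C(\sqrt M+Mh^\beta).
$$
Choosing $M=R^{1/3}$ gives
$$
\int_0^T\!\!\int_O\rho^\gamma\mathbf 1_{\{\rho>R\}}\le C(R^{-1/6}+h^\beta)\qquad(R\ge1). \tag{4.9}
$$

**Step 4: conclusion.** Let $3/2<q_0<\gamma+1/6$ and $R_0=h^{-6\beta}$. Dyadic summation of (4.9) bounds $\int_0^T\int_O\rho^{q_0}\mathbf 1_{\{\rho\le R_0\}}$. Above $R_0$, interpolate between (4.9) and (4.1):
$$
\int_0^T\!\!\int_O\rho^{q_0}\mathbf 1_{\{\rho>R_0\}}\le Ch^{\beta(1-\vartheta)-(1+\varepsilon)\vartheta},\qquad\vartheta=\frac{3(q_0-\gamma)}{2\gamma}.
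$$
At $q_0=3/2$, positivity of this exponent is exactly condition (1.4). So $\rho$ is bounded in $L^{q_0}_{\rm loc}$ for some $q_0>3/2$.

Now $|m|=|z|^{4/5}\rho^{3/5}|\hat u|^{1/5}$. Hölder's inequality bounds $m$ in $L^sL^r_{\rm loc}$ with
$$
\frac1s=\frac1{10}+\frac3{5q_0}<\frac12,\qquad\frac1r=\frac{13}{30}+\frac3{5q_0}<\frac56 .
$$

For $m^\triangleleft$ we must also treat the first time step. Decrease the exponents so that $s\le3$ and $r\le5/4$. Since $m^0$ is bounded in $L^{8/7}$, an inverse inequality gives $\Delta t^{1/s}\|m^0\|_r\le Ch^{1/3-9/40}\le C$. ∎

## 5. Proof of Theorem 1

### Regularization

Let $h=h_n$. Let $\eta_n$ be a standard even mollifier of radius $h|\log h|$. We apply Theorem 2 to
$$
\rho_n=\tilde\rho_h,\qquad m_n=\eta_n*\tilde m_h,\qquad u_n=\eta_n*u_h,\qquad f_n=\eta_n*f_h,
$$
with $s,r$ from Proposition 4. By (3.2) and $h\|\nabla\eta_n\|_1\to0$, the three differences
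$$
\nabla u_n-\eta_n*\nabla_hu_h,\qquad \operatorname{div}u_n-\eta_n*\operatorname{div}_hu_h,\qquad \mu\nabla u_n+\nu(\operatorname{div}u_n)\mathbb I-\eta_n*\mathbb S_h \tag{5.1}
$$
tend to zero in $L^2$. In Scheme I this holds on all of $\mathbb R^d$, so any weak limit $u$ lies in $L^2H_0^1$. After extraction, (H1) holds.

For $g\in Q_h$, $|y|\le2h|\log h|$ and small $h$,
$$
\|g(\cdot+y)-g\|_{L^2(\Omega')}\le C|\log h|^d\|Jg\|_2. \tag{5.2}
$$
To see this, sum the jumps along the segment $[x,x+y]$. For a.e. $x$ the sum is at most $Ch^{-d}\int_{|x'-x|\le Ch|\log h|}Jg\,dx'$. Then apply Young's inequality.

The pair $(\rho_h^{\gamma/2},\hat u_h)$ is bounded in $L^2(Q)$. Since $\varepsilon<1$, (3.1), (3.5) and (5.2) imply the following.

**(V)** If $g_h$ is a fixed continuous function of $(\rho_h,\hat u_h)$, then $Jg_h$, $W(g_h)$ and $g_h(\cdot+y_h)-g_h$ tend to zero in measure, for any $|y_h|\le2h|\log h|$.

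By (3.4) and (3.5), $\delta_t\rho_h$ and $\delta_tm_h=\hat u_h\delta_t\rho_h+\rho_h^\triangleleft\delta_t\hat u_h$ also tend to zero in measure.

If a sequence tends to zero in measure and is bounded in a mixed Lebesgue space, then it tends to zero in norm for all strictly smaller exponents. Averaging over translations extends this conclusion to $\eta_n*g_h-g_h$. In particular, $u_n-\hat u_h$ and $m_n-m_h$ tend to zero in measure.

### Verification of (H2)

By Proposition 4, the quantities
$$
W(m_h),\qquad\delta_tm_h,\qquad\eta_n*(m_h\otimes\hat u_h)-m_n\otimes u_n
$$
are bounded in $L^{q_1}_{\rm loc}$ for some $q_1>1$. They tend to zero in measure, hence in $L^q_{\rm loc}$ for $q<q_1$.

By (3.5) and (5.2), $\eta_n*\mathbb P_h-p(\rho_n)\mathbb I$ is $O(|\log h|^dh^{(1-\varepsilon)/2})$ in $L^1_{\rm loc}$. It is $O(h^{-d})$ in $L^\infty$. So it tends to zero in $L^q_{\rm loc}$ if $d(q-1)<(1-\varepsilon)/2$.

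Fix $q>1$ satisfying these conditions and $q'>d$. Use (3.8) with $\psi=\eta_n*v$, where $v\in L^{q'}W_0^{1,q'}(\Omega')$. Morrey's inequality gives $\|\Pi\psi-\psi\|_\infty\le Ch^{1-d/q'}\|\nabla v\|_{q'}$, which controls the force term.

Together with (5.1), these estimates bound the residual of the equation in (H2) by $o(1)\|\nabla v\|_{L^{q'}(Q)}$. By the Hahn–Banach theorem, the residual equals $\operatorname{div}\Sigma_n$ with $\Sigma_n\to0$ in $L^q$.

### Verification of (H3) and (H4)

Let $b\in\mathcal B$ and $g_h=b^\sharp(\rho_h)$. By (3.7),
$$
\Lambda_n^b(\theta)-\iint\omega^b\theta=\iint\big(j(b(\rho_h))-b(\rho_n)u_n\big)\cdot\nabla\theta+\iint\big(g_h\operatorname{div}_hu_h-b^\sharp(\rho_n)\operatorname{div}u_n\big)\theta .
$$
We show that the right side is $o(1)\|\theta\|_{L^sW^{1,r}}$.

The compositions of $b$ and $b^\sharp$ with the densities are bounded in $L^\infty L^\ell$ for all finite $\ell$. So the first bracket is bounded in $L^2L^{r_1}$ for some $r_1>r'$. It tends to zero in measure by (3.7) and (V), hence in $L^{s'}L^{r'}$.

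For the second integral, Rellich's theorem provides $\ell>2$ such that
$$
\|\theta\|_{L^\ell(Q)}\le C\|\theta\|_{L^sW^{1,r}},\qquad \sup_{|y|\le h|\log h|}\|\theta(\cdot+y)-\theta\|_{L^\ell(Q)}\le o(1)\|\theta\|_{L^sW^{1,r}} .
$$
Both $b^\sharp(\rho_n)-g_h$ and the translation increments of $g_h$ tend to zero locally for every finite Lebesgue exponent. By (5.1), the second integral therefore equals, up to an error of the required size,
$$
\iint\operatorname{div}_hu_h\,\big(g_h\theta-\eta_n*(g_h\theta)\big).
$$
The same translation estimates give $\|g_h\theta-\eta_n*(g_h\theta)\|_{L^2(Q)}\le o(1)\|\theta\|_{L^sW^{1,r}}$.

Now (H3) follows from $\omega^b\ge0$, and (H4) follows from (3.6).

Theorem 2 applies and gives (1.3). By (3.5), the convergence of $\rho_n$ implies $\rho_h\to\rho$ in $L^1(Q)\cap L^\gamma_{\rm loc}$.

### Momentum and convection

Since $\sqrt{\rho_h}\to\sqrt\rho$ in $L^2$, we have $\sqrt{\rho_h}\hat u_h\rightharpoonup\sqrt\rho\,u$ in $L^2$ and $m_h\rightharpoonup\rho u$ in $L^1$.

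By (H2), $\int m_n\cdot\psi$ is bounded in $W^{1,q}(0,T)$ for each $\psi\in C_c^\infty(\Omega)$. Lemma 3, with $g_n=m_n-\rho u$ and $N_n=u_n$, gives $m_n\otimes u_n\rightharpoonup\rho u\otimes u$ in $L^q_{\rm loc}$. The same then holds for $m_h\otimes\hat u_h$.

Taking traces gives convergence of the local $L^2$ norms of $\sqrt{\rho_h}\hat u_h$, and hence its strong convergence in $L^2_{\rm loc}$. Since $m_h$ is bounded in $L^{2\gamma/(\gamma+1)}(Q)$, it follows that $m_h\to\rho u$ in $L^1(Q)$.

### The magnetic field

We use the standard discrete compactness argument for edge elements. Let $S_h\subset H_0^1$ be the nodal space, so that $\nabla S_h\subset\mathcal N_h$. Let $I_h$ be the edge interpolant.

There are uniformly $L^2$-bounded projections $P_h$ onto $\mathcal N_h$ with $P_h\nabla H^1_0\subset\nabla S_h$. For Scheme I see [23]. For Scheme II take
$$
P_hv=I_h\int_{(0,1)^d}v(\cdot+hy)\prod_i(4-6y_i)\,dy .
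$$
This is a projection because $\int_0^1(4-6y)\,dy=1$ and $\int_0^1y(4-6y)\,dy=0$. In both cases, density gives $P_hv\to v$ for every $v\in L^2$.

Split $B_h=\nabla\pi_h+B_h^\perp$, with $\pi_h\in S_h$ and $B_h^\perp\perp\nabla S_h$. By (1.2), $\nabla\pi_h$ does not depend on time. Hence $\|\nabla\pi_h\|_2\le\|B_h^0-B_0\|_2\to0$.

Let $B_h^\circ$ be the projection of $B_h^\perp$ onto $(\nabla H_0^1)^\perp$. It is bounded in $L^2(0,T;\mathcal X)$, where $\mathcal X=\{v\in H_0(\operatorname{curl}):\operatorname{div}v=0\}$. This space embeds compactly in $L^2$ [24]. The field $B_h^\perp-P_hB_h^\circ$ lies in $\nabla S_h$, so it is orthogonal to $B_h^\perp-B_h^\circ$. Therefore
$$
\|B_h^\perp-B_h^\circ\|_2\le\|B_h^\circ-P_hB_h^\circ\|_2\le o(1)\|B_h^\circ\|_{\mathcal X}.
$$
Thus $B_h-B_h^\circ\to0$ in $L^2(Q)$. After extraction, $B_h\rightharpoonup B\in L^2(0,T;\mathcal X)$.

For $\psi\in C_c^\infty(\Omega)$, (1.2) bounds $\int\tilde B_h\cdot I_h\psi$ in $H^1(0,T)$. Also $\delta_tB_h\to0$ in $L^2(Q)$ by (3.4). Lemma 3, with $g_n=B_h-B$ and $N_n=B_h^\circ$, now gives $\iint(B_h-B)\cdot B_h\to0$. So $B_h$ and $B_h^\triangleleft$ converge to $B$ in $L^2(Q)$. Consequently
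$$
f_h\rightharpoonup\operatorname{curl}B\times B,\qquad u_h\times B_h^\triangleleft\rightharpoonup u\times B\qquad\text{in }L^1(Q).
$$

### Passage to the limit

The quantity $W(\rho_h)$ tends to zero in measure. It is bounded in $L^\ell(Q)$ for some $\ell>1$, because $\gamma>6/5$ when $d=3$. By (3.7), $j(\rho_h)\to\rho u$ in $L^1$. The identity $\partial_t\tilde\rho_h+\operatorname{div}j(\rho_h)=0$ then gives the continuity equation.

Every nonlinear term in (H2) has been identified, so the momentum equation follows.

For the induction equation, test (1.2) with $I_h\psi$, where $\psi$ is smooth. Then $I_h\psi$, $\partial_tI_h\psi$ and $\operatorname{curl}I_h\psi$ converge uniformly, and we can pass to the limit.

The initial terms converge by assumption. The energy inequality follows from (3.4) by lower semicontinuity. This proves Theorem 1. ∎
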